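\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

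\title[Surfaces of Cassels--Schinzel type]{Density of rational points on all K3 surfaces\\ of Cassels--Schinzel type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rational points on the elliptic K3 surface
$$d(1+a^2T^4)Y^2=X^3-X$$
are dense in the Zariski topology and in the real topology, for all non-zero rational numbers $a$ and $d$. This includes the surfaces whose fibres all have root number $+1$. The fibres of positive rank form a non-thin set, and for $a=2$ the surface has the Hilbert property over $\BQ$. The proof combines descent in a non-isotrivial family of genus one curves, the Gowers uniformity of the primes, and the recent $2$-converse theorem for elliptic curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Surfaces of Cassels--Schinzel type -- an overview}
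For $a,d\in\BQ^*$, consider the K3 surface with affine model
\begin{equation}\label{eq:CS}
\FS^{d,a}:\ d(1+a^2T^4)Y^2=X^3-X .
\end{equation}
Write $\BE^n$ for the elliptic curve $ny^2=x^3-x$. The fibre of \eqref{eq:CS} over $T=t$ is $\BE^{d(1+a^2t^4)}$. Let $\CF^{d,a}$ be the set of $t\in\BQ$ for which it has positive rank. Cassels and Schinzel \cite{CS} observed that $\FS^{7,1}$ has only torsion sections over $\BQ$, although all its fibres have root number $-1$. At the other extreme, if $d\equiv1\bmod 8$ is a positive square-free integer, all fibres of $\FS^{d,1}$ have root number $+1$ (cf. \cite[\S4.1]{Huang}). Then even the parity conjecture does not provide a fibre of positive rank.

If the rational points of a K3 surface over $\BQ$ are Zariski dense, a conjecture of Mazur \cite{Mazur} predicts that their real closure is a union of connected components. A conjecture of Corvaja and Zannier \cite{CZ} predicts that they form a non-thin set, which is the \emph{Hilbert property} (HP).

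Huang \cite{Huang} approached these questions through the genus one curves $\CH_a^C:Cs^2=1+a^2t^4$ and the condition
\begin{equation}\label{eq:SPR}
\CH_a^C(\BQ)\text{ and }\BE^{dC}(\BQ)\text{ are both infinite.}\tag{SPR($C$)}
\end{equation}
He proved Zariski density and real density in the following cases, where $p$ is a prime \cite[Theorems 1.4 and 4.1, \S4.3]{Huang}:
\begin{itemize}
\item $a=1$, and $d\in\{1,7,41\}$ or $d=17p$ with $p\equiv5,7\bmod 8$;
\item $a=2$, and $d\in\{p,2p\}$ with $p\equiv 3\bmod 4$.
\end{itemize}
He verified \eqref{eq:SPR} for one $C$ in the first case and for infinitely many $C$ in the second. The Hilbert property was left open, see also \cite{GH}.

\subsection{Results and layout}
We remove all restrictions on the parameters.

\begin{theorem}\label{thm:main}
Let $a,d\in\BQ^*$ be arbitrary.
\begin{enumerate}
\item The set $\FS^{d,a}(\BQ)$ is Zariski dense, and it is dense in $\FS^{d,a}(\BR)$.
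\item The set $\CF^{d,a}$ is dense in $\BP^1(\BR)$ and is not thin.
\item The condition \eqref{eq:SPR} holds for infinitely many classes $[C]\in\BQ^*/\BQ^{*2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:HP}
For every $d\in\BQ^*$, the surface $\FS^{d,2}$ has (HP) over $\BQ$. More generally, for all $a,d\in\BQ^*$, the surface $\FS^{d,a}$ has (HP) over every number field in which one of $-1,2a,-2a$ is a square.
\end{theorem}

The proofs use the following $2$-converse theorem of OpenAI.

\begin{theorem}[{\cite[Theorem 1.1]{OA}}]\label{thm:converse}
Let $E$ be an elliptic curve over $\BQ$ with $E(\BQ)[2]\neq0$. If its $2^\infty$-Selmer group has corank $0$ or $1$, then the rank of $E(\BQ)$ equals this corank and $\Sha(E)$ is finite.
\end{theorem}

At present \cite{OA} is a preprint. It enters only through Lemma \ref{le:rankone}, and only through the finiteness of $\Sha(E)[2^\infty]$. To our knowledge, Theorem \ref{thm:main} was not known even assuming the finiteness of all Tate--Shafarevich groups.

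Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} have recently combined Theorem \ref{thm:converse} with Swinnerton-Dyer's descent-fibration method \cite{SD,CSS}. For Kummer surfaces they follow \cite{SSD,HS,Harpaz} and find a common quadratic twist in which two elliptic curves have rank one. Their hypotheses exclude \eqref{eq:CS}. In fact this strategy cannot succeed for $a=1$, since the Jacobian of $\CH_1^C$ has root number $+1$ whenever $\CH_1^C(\BQ)\ne\varnothing$.

We apply Swinnerton-Dyer's method to a different, non-isotrivial, pencil of genus one curves, which lives on a double cover of $\FS^{d,a}$. It degenerates where $\alpha\beta(\alpha^2+\beta^2)=0$, so it also lies outside the scope of \cite[\S3]{CTS}, where the singular fibres are rational. Simultaneous prime values of such forms are the subject of work of Green and Sawhney \cite{GS}, see also \cite{AW}. We need prescribed local behaviour, but our descent has a use for one extra small prime factor, and this permits a short direct argument.

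Section \ref{se:pencil} introduces the pencil and reduces both theorems to the existence of one non-trivial rational point. Section \ref{se:primes} contains the result on primes. Section \ref{se:descent} finds the point by $2$-descent, except for an explicit list of pairs $(d,a)$. These are settled in Section \ref{se:exceptional}, where one infinite family requires a second descent. Section \ref{se:remarks} records what remains open.

Throughout, $u\sim u'$ means that $u/u'$ is a non-zero square in the field under consideration. After rescaling $T$ and $Y$ and changing the signs of $a$ and $X$, we may and do assume that \emph{$a$ and $d$ are positive square-free integers}. We let $b$ be the square-free integer with
$$b\sim 2ad.$$

\section{A non-isotrivial pencil of genus one curves}\label{se:pencil}

\subsection{Preliminaries on Selmer groups}
Let $E/\BQ$ be an elliptic curve with $E[2]\subset E(\BQ)$. Let $\Sel(E)$ be its $2$-Selmer group and $\delta:E(\BQ)\to\Sel(E)$ the Kummer map. Let $\Sel^\circ(E)\subset\Sel(E)$ be the kernel of the Cassels--Tate pairing $\langle\ ,\ \rangle$ on $\Sel(E)$, which we write with values in $\{\pm1\}$. This pairing is alternating, so $\Sel^\circ(E)$ has even codimension. It contains the two-dimensional space $\delta(E(\BQ)_{\rm tor})$. In particular $\dim\Sel(E)=3$ implies $\Sel^\circ(E)=\Sel(E)$.

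\begin{lemma}[{cf. \cite[Corollary 1.3]{CTS}}]\label{le:rankone}
If $\dim\Sel^\circ(E)=3$, then $E(\BQ)$ has rank one and $\delta(E(\BQ))=\Sel^\circ(E)$.
\end{lemma}
\begin{proof}
The group $\Sel^\circ(E)$ contains $\delta(E(\BQ))$, and its image in $\Sha(E)$ contains the $2$-torsion of the maximal divisible subgroup. So the $2^\infty$-Selmer corank is at most one, and $\Sha(E)$ is finite by Theorem \ref{thm:converse}. Hence $\dim\Sha(E)[2]$ is even. As $\dim\Sel(E)$ is odd, the rank is one and $\dim\delta(E(\BQ))=3$.
\end{proof}

\subsection{The pencil}
Call a rational point of \eqref{eq:CS} \emph{non-trivial} if $Y\neq0$ and $aT^2\neq0,1$. We shall repeatedly use the $2$-isogeny expressed by
\begin{equation}\label{eq:isogeny}
X=\frac{1+z^2}{2z}\quad\Longrightarrow\quad X^3-X=2z(1+z^2)\Big(\frac{z^2-1}{4z^2}\Big)^2 .
\end{equation}
For $\alpha,\beta\in\BQ^*$ put
$$N=\alpha^2+\beta^2,\quad M=bN,\quad \tau=at^2,\quad U=\alpha\tau-\beta,\quad V=\beta\tau+\alpha .$$
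Define a genus one curve in the $(t,w)$-plane and an elliptic curve by
$$\CC_{\alpha,\beta}:\ dw^2=2NUV,\qquad E_{\alpha,\beta}:\ y^2=x(x+M\alpha^2)(x-M\beta^2).$$
We have $U^2+V^2=N(1+a^2t^4)$. So \eqref{eq:isogeny} with $z=U/V$ gives a map
\begin{equation}\label{eq:map}
\CC_{\alpha,\beta}\dashrightarrow\FS^{d,a},\qquad (X,Y,T)=\Big(\frac{U^2+V^2}{2UV},\ \frac{w(U^2-V^2)}{4U^2V^2},\ t\Big).
\end{equation}
It sends all but finitely many rational points to non-trivial points. On the other hand,
\begin{equation}\label{eq:CtoE}
x=M\alpha\beta\tau\quad\Longrightarrow\quad x(x+M\alpha^2)(x-M\beta^2)=ab\,NUV\,(M\alpha\beta t)^2 .
\end{equation}
Since $ab\sim2d$, we obtain the following.

\begin{lemma}\label{le:class}
If $E_{\alpha,\beta}(\BQ)$ contains a point of infinite order with $x\sim aM\alpha\beta$, then $\CC_{\alpha,\beta}(\BQ)$ is infinite.
\end{lemma}
\begin{proof}
The odd multiples of this point also satisfy $x\sim aM\alpha\beta$. By \eqref{eq:CtoE} they lift to $\CC_{\alpha,\beta}(\BQ)$.
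\end{proof}

\subsection{One point is enough}

\begin{proposition}\label{prop:onepoint}
If $\FS^{d,a}$ has a non-trivial rational point, then Theorems \ref{thm:main} and \ref{thm:HP} hold for $(d,a)$.
\end{proposition}

\begin{proof}
\emph{Density.} Here we follow \cite[\S4.3]{Huang}. Let $(X_0,Y_0,T_0)$ be the point and put $C=1+a^2T_0^4$. The rational torsion of any $\BE^n$ is $\BE^n[2]$, so $\BE^{dC}$ has positive rank. By \eqref{eq:isogeny} with $z=\tau$, the curve $\CH_a^C$ maps onto $\BE^{2aC}$, and the image of the rational point $(t,s)=(T_0,1)$ is not $2$-torsion. Hence \eqref{eq:SPR} holds.

An infinite group of rational points on an elliptic curve is dense in every real component that it meets. Each real component of $\BE^{dC}$ contains a rational $2$-torsion point, and the two real components of $\CH_a^C$ are exchanged by $s\mapsto -s$. So rational points are dense in the real locus of $\BE^{dC}\times\CH_a^C$. The map $((x,y),(t,s))\mapsto(x,y/s,t)$ reaches every real point of \eqref{eq:CS}. This proves Theorem \ref{thm:main}(1) and the density of $\CF^{d,a}$.

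\emph{Non-thinness.} By \eqref{eq:isogeny}, the curve $dCy^2=2z(1+z^2)$ is isogenous to $\BE^{dC}$. Hence the pairs $(\tau,z)=(at^2,z)$ with $t,z\in\BQ$, $1+\tau^2\sim C$ and $2z(1+z^2)\sim dC$ are Zariski dense in the plane. For such a pair, outside a fixed curve, take $\alpha=1$ and $\beta=(\tau-z)/(1+\tau z)$. Then $U/V=z$ and $N\sim(1+\tau^2)(1+z^2)$, so $2NUV\sim d$. By \eqref{eq:CtoE}, $x=M\beta\tau$ is the abscissa of a rational point of $E_{1,\beta}$. The resulting pairs $(\beta,x)$ are Zariski dense, whereas by Mazur's bound on torsion those coming from torsion points lie on a curve. By Lemma \ref{le:class}, $\CC_{1,\beta}(\BQ)$ is infinite for infinitely many $\beta$.

Let $Y_j\to\BP^1$ be finitely many covers of degree at least two by smooth projective geometrically integral curves. The double cover $t:\CC_{1,\beta}\to\BP^1$ is branched where $at^2\in\{\beta,-1/\beta\}$. Choose $\beta$ as above so that none of these points is a branch point of any $Y_j$. Then $Y_j\times_{\BP^1}\CC_{1,\beta}$ is a smooth geometrically integral curve ramified over $\CC_{1,\beta}$, so it has genus at least two. By Faltings' theorem and \eqref{eq:map}, all but finitely many elements of $t(\CC_{1,\beta}(\BQ))$ lie in $\CF^{d,a}$ and lift to no $Y_j(\BQ)$. This proves (2).

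By the first paragraph, each $t\in\CF^{d,a}$ with $at^2\ne0,1$ gives \eqref{eq:SPR} with $C=1+a^2t^4$. The $t$ for which this value lies in a given square class form a thin set. So (3) follows from (2).

\emph{The Hilbert property.} We use the main theorem of Demeio \cite{Demeio}. It says that a smooth projective surface over a number field $k$, with Zariski dense $k$-points and with at least two genus one fibrations over $\BP^1_k$, has (HP) if the complement of the curves contracted by all these fibrations is simply connected.

Suppose that one of $-1,\pm2a$ is a square in $k$. Since $1+a^2T^4=(aT^2)^2+1=(aT^2\pm1)^2\mp2aT^2$, we can write $1+a^2T^4=q_1q_2$ with quadratic $q_1,q_2\in k[T]$. For $e\in\{0,\pm1,\infty\}$ let $l_e$ be a linear form on $\BP^1_X$ vanishing at $e$. The K3 model of \eqref{eq:CS} is a double cover of the blow-up of $\BP^1_X\times\BP^1_T$ at the sixteen points $(e,\theta)$, where $\theta$ is a root of $q_1q_2$. Only the sixteen curves above these points are contracted by both fibrations $X$ and $T$.

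For $e\ne e'$ consider the pencil $(l_eq_2:l_{e'}q_1)$. It has four simple base points, given by $l_e=q_1=0$ and $l_{e'}=q_2=0$. So it defines a morphism on the K3 surface which is non-constant on the four corresponding curves. A general member of the pencil is parametrized by $T$. On it $l_e$ and $l_{e'}$ become constant multiples of $q_1$ and $q_2$, and the other two linear forms become coprime separable quadratics. Its double cover therefore has genus one. As $(e,e')$ varies, each of the sixteen curves is horizontal for some fibration. A K3 surface is simply connected, so Demeio's theorem applies.
\end{proof}

\section{Almost prime values of $\alpha$, $\beta$ and $\alpha^2+\beta^2$}\label{se:primes}

The goal of this section is the following substitute for Schinzel's hypothesis.

\begin{proposition}\label{prop:primes}
Let $S$ be a finite set of primes containing $2$. For $v\in S$ let $\alpha_v,\beta_v\in\BZ_v$ satisfy $\alpha_v\beta_v(\alpha_v^2+\beta_v^2)\neq0$. There exist positive integers $\alpha,\beta$, arbitrarily close to $\alpha_v,\beta_v$ for all $v\in S$, and distinct primes $\ell,p,q,r\notin S$, such that
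\begin{enumerate}
\item $\alpha/p$, $\beta/q$ and $(\alpha^2+\beta^2)/(\ell^2r)$ are $S$-units;
\item $\ell\equiv1\bmod 8\prod_{v\in S}v$;
\item $\alpha^2+\beta^2$ is a square in $\BQ_\ell$, and $\alpha$ is not.
\end{enumerate}
\end{proposition}

We take $\alpha+i\beta=\nu\lambda^2z$ with $\nu$ fixed and $\lambda,z$ Gaussian primes. The idea of controlling such bilinear sums by Gowers norms comes from \cite{FH,GS}. It is easy to implement here because $\lambda$ may be taken of logarithmic size.

\subsection{Analytic tools}
Let $H$ be large. For $f:\BZ\to\BR$ supported in $[1,H]$, define the Gowers norm by
$$\|f\|^8=H^{-4}\sum_{n\in\BZ,\,h\in\BZ^3}\ \prod_{\omega\in\{0,1\}^3}f(n+\omega\cdot h).$$
Let $\Lambda'(n)$ be $\log n$ if $n$ is prime and $0$ otherwise. Let $\Lambda_w(n)=\prod_{s<w}\frac{s}{s-1}\mathbf 1_{s\nmid n}$, where $s$ runs over primes. Both functions are set to zero outside $[1,H]$.

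\begin{lemma}\label{le:gowers}
For fixed $B>0$ and $w=(\log H)^B$, we have $\|\Lambda'-\Lambda_w\|\ll_B(\log H)^{-B/8}$.
\end{lemma}
\begin{proof}
Let $Q=\exp((\log H)^{1/10})$. Leng's theorem gives $\|\Lambda'-\Lambda_Q\|\ll_A(\log H)^{-A}$ for every $A$. (See \cite[\S5]{Leng} or \cite[\S4]{MTW}. The contribution of a possible exceptional zero is absorbed by Siegel's theorem, as in \cite[\S2]{TT}, and prime powers are negligible.)

Next expand $\|\Lambda_Q-\Lambda_w\|^8$ as an alternating sum of $2^8$ terms. By the fundamental lemma of the sieve, as in \cite[\S5]{TT}, each term equals $c\prod_{s<Q}\sigma_s+O_A((\log H)^{-A})$. Here $c\ll1$ is a volume common to all terms and $\sigma_s$ is the normalized local density. The eight forms $n+\omega\cdot h$ are pairwise independent modulo every prime, so $\sigma_s=1+O(s^{-2})$. For $s<w$ the factor $\sigma_s$ is the same in all terms. Hence the alternating sum is $O(1/w)$.
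\end{proof}

\begin{lemma}\label{le:vonneumann}
Let $\psi_1,\dots,\psi_4:\BZ^2\to\BZ$ be affine forms whose linear parts are pairwise independent, with coefficients bounded by $D\geqslant2$. If $f_1,\dots,f_4$ are supported in $[1,H]$ and bounded by $J$, then
$$\sum_{n\in\BZ^2}\prod_{j=1}^4f_j(\psi_j(n))\ll D^{O(1)}J^3H^2\min_j\|f_j\|.$$
\end{lemma}
\begin{proof}
By symmetry it suffices to obtain the bound with $\|f_4\|$. The image of $(\psi_1,\psi_2)$ is a union of residue classes modulo its index $\Delta\leqslant2D^2$. On each class write $(\psi_1,\psi_2)=(x_0+\Delta x,y_0+\Delta y)$ with $1\leqslant x_0,y_0\leqslant\Delta$. Only $0\leqslant x,y\leqslant H$ contribute. The forms $\psi_3,\psi_4$ are integral affine forms in $(x,y)$ with linear coefficients $O(D^2)$. Their constant terms are $O(D^2H)$ unless the sum is empty. So the sum can be evaluated modulo a prime $P\asymp D^4H$, chosen large enough that no wrap-around occurs and that $x,y,\psi_3,\psi_4$ stay pairwise independent. The generalized von Neumann inequality on $\BZ/P$ (three applications of Cauchy--Schwarz, cf. \cite[Appendix C]{GT}) bounds it by $P^2J^3\|f_4\|_{U^3(\BZ/P)}\leqslant P^2J^3\|f_4\|$.
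\end{proof}

Let $\CP$ be the set of Gaussian integers of prime norm. We need Mitsui's Siegel--Walfisz theorem \cite{Mitsui} in the following form. Fix $A>0$. For a rectangle $\mathcal R\subset\{|z|\leqslant Z\}$, an integer $1\leqslant k\leqslant(\log Z)^A$ and $z_1\in\BZ[i]$ prime to $k$,
\begin{equation}\label{eq:mitsui}
\#\{z\in\CP\cap\mathcal R:z\equiv z_1\bmod k\}=\frac{2}{\pi\,\#(\BZ[i]/k)^*}\int_{\mathcal R,\,|z|\geqslant2}\frac{dx\,dy}{\log|z|}+O_A\Big(\frac{Z^2}{(\log Z)^A}\Big).
\end{equation}
One passes from sectors to rectangles by cutting into small polar boxes.

\subsection{Proof of Proposition \ref{prop:primes}}
Choose $\nu\in\BZ[i]$, composed of primes above $S$, such that $(\alpha_v+i\beta_v)/\nu$ is a unit of $\BZ[i]\otimes\BZ_v$ for each $v\in S$. Let $m$ be a high power of $\prod_{v\in S}v$, and let $z_0\in\BZ[i]$ be congruent to these units modulo $m$. Put $A_1=\prod_{v\in S} v^{\ord_v\alpha_v}$ and $A_2=\prod_{v\in S} v^{\ord_v\beta_v}$. If $\lambda\equiv1$ and $z\equiv z_0\bmod m$, then $\alpha+i\beta=\nu\lambda^2z$ satisfies the required approximation, and
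$$\psi_{\lambda,1}(z)=\operatorname{Re}(\nu\lambda^2z)/A_1,\qquad \psi_{\lambda,2}(z)=\operatorname{Im}(\nu\lambda^2z)/A_2$$
are integers prime to $m$. Implied constants may depend on these choices.

Put $K=(\log H)^4$, $Z=H/K^2$ and
$$\CL=\{\lambda\in\CP:\ \lambda\equiv1\bmod m,\ K<|\lambda|\leqslant2K\},\qquad\text{so that }\ \#\CL\gg(\log H)^7 .$$
For $\lambda\in\CL$ the prime $\ell=|\lambda|^2$ satisfies (2). Let $\Omega_\lambda$ be the set of $z\equiv z_0\bmod m$, prime to $\ell$, such that $|\nu z|^2$ is a residue and $\operatorname{Re}(\nu\lambda^2z)$ is a non-residue modulo $\ell$. We have
$$2\operatorname{Re}(\nu\lambda^2z)\equiv2i\operatorname{Im}(\nu\lambda^2z)\equiv\nu\lambda^2z\bmod\bar\lambda .$$
So these conditions prescribe the quadratic characters of $z$ modulo $\bar\lambda$ and modulo $\lambda$, and they select a quarter of the invertible classes modulo $\ell$. Also $\psi_{\lambda,1}\psi_{\lambda,2}$ is prime to $m\ell$ on $\Omega_\lambda$.

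Let $w=(\log H)^B$, with $B$ a large absolute constant, and set
$$F_\lambda=\mathbf 1_{\Omega_\lambda}\,\Lambda'(\psi_{\lambda,1})\Lambda'(\psi_{\lambda,2}),\qquad F^\flat_\lambda=\mathbf 1_{\Omega_\lambda}\,\Lambda_w(\psi_{\lambda,1})\Lambda_w(\psi_{\lambda,2}),\qquad G_\lambda=F_\lambda-F_\lambda^\flat .$$
These functions are $O((\log H)^2)$. They are supported in the rectangle $\mathcal R_\lambda=\{1\leqslant\psi_{\lambda,1},\psi_{\lambda,2}\leqslant H\}$, which has sides $\asymp Z$ and lies in a disc $|z|\ll Z$.

\emph{The main term.} By \eqref{eq:mitsui}, the set $\mathcal A=\CP\cap\Omega_\lambda\cap\mathcal R_\lambda$ has $\asymp Z^2/\log H$ elements. For a prime $s\nmid m\ell$, multiplication by $\nu\lambda^2$ permutes $(\BZ[i]/s)^*$. So the proportion of invertible classes with $s\mid\psi_{\lambda,1}\psi_{\lambda,2}$ is
$$g(s)=\frac{2(s-1)}{\#(\BZ[i]/s)^*}=\frac2{s-\big(\frac{-1}s\big)}\leqslant\frac12 .$$
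Extend $g$ multiplicatively and fix $u>0$. For square-free $k\leqslant w^u$ prime to $m\ell$, \eqref{eq:mitsui} shows that the number of $z\in\mathcal A$ with $k\mid\psi_{\lambda,1}\psi_{\lambda,2}$ is $g(k)\#\mathcal A+O_A(Z^2(\log H)^{-A})$ for every $A$. Take $u$ to be a large absolute constant. The fundamental lemma in dimension two \cite[Theorem 6.9]{FI} then gives $\gg\#\mathcal A/(\log w)^2$ elements for which $\psi_{\lambda,1}\psi_{\lambda,2}$ has no prime factor below $w$. Hence, uniformly in $\lambda$,
\begin{equation}\label{eq:mainterm}
\sum_{z\in\CP}F_\lambda^\flat(z)\gg Z^2/\log H .
\end{equation}

\emph{The error term.} By Cauchy--Schwarz,
$$\Big|\sum_{z\in\CP}\sum_{\lambda\in\CL}G_\lambda(z)\Big|^2\ll Z^2\sum_{\lambda,\lambda'\in\CL}\ \sum_{z\in\BZ[i]}G_\lambda(z)G_{\lambda'}(z).$$
If $\lambda=\lambda'$, the inner sum is $O(Z^2(\log H)^4)$. If $\lambda\ne\lambda'$, they are not associates, so $(\lambda/\lambda')^2$ has different valuations at $\lambda$ and $\bar\lambda$. It is therefore neither real nor purely imaginary, and the four forms $\psi_{\lambda,j},\psi_{\lambda',j}$ are pairwise independent. Split the inner sum into residue classes modulo $m|\lambda\lambda'|^2$. On each class $G_\lambda G_{\lambda'}$ is zero or a sum of four products as in Lemma \ref{le:vonneumann}, with $D=K^{O(1)}$ and with some $f_j$ equal to $\Lambda'-\Lambda_w$. By Lemma \ref{le:gowers} the inner sum is $\ll K^{O(1)}H^2(\log H)^{-B/8}$, where the exponent of $K$ does not depend on $B$. This is $O(Z^2/\#\CL)$ if $B$ is large enough. Thus
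$$\sum_{z\in\CP}\sum_{\lambda\in\CL}G_\lambda(z)\ll Z^2(\#\CL)^{1/2}(\log H)^2\ll\#\CL\cdot Z^2(\log H)^{-3/2}.$$

Comparing with \eqref{eq:mainterm}, for large $H$ we find $\lambda\in\CL$ and $z\in\CP$ with $F_\lambda(z)>0$. Take $p=\psi_{\lambda,1}(z)$, $q=\psi_{\lambda,2}(z)$ and $r=|z|^2$. These primes do not divide $m\ell$. If two of them were equal, that prime would divide $\alpha$ and $\beta$, hence $z$, which is impossible since $z$ has prime norm. \qed

\section{Descent in the pencil}\label{se:descent}

Call $(d,a)$ \emph{exceptional} if $b=1$, or if $d=1$ and $b$ is $2$ or a prime $\equiv\pm1\bmod8$. In this section we prove:

\begin{proposition}\label{prop:generic}
If $(d,a)$ is not exceptional, then $\FS^{d,a}$ has a non-trivial rational point.
\end{proposition}

\subsection{Local Kummer images}
We write the Kummer map of $E_{\alpha,\beta}$ as $\delta(x,y)=(x+M\alpha^2,\,x-M\beta^2)$, with values in pairs of square classes. The product of the two coordinates is the class of $x$. The points $(-M\alpha^2,0)$ and $(M\beta^2,0)$ have images
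\begin{equation}\label{eq:torsion}
(N,-b)\quad\text{and}\quad(b,N).
\end{equation}
Let $v$ be a place, and let $\alpha,\beta\in\BQ_v$ satisfy $\alpha\beta N\ne0$. Put $L_v=\delta(E_{\alpha,\beta}(\BQ_v))\subset(\BQ_v^*/\BQ_v^{*2})^2$. Its order depends only on $v$ and equals $4$ for odd primes. At an odd prime of good reduction it consists of the pairs of units. Every class in $L_v$ is represented by a point with $y\ne0$, so $L_v$ is a locally constant function of $(\alpha,\beta)$. It is isotropic for the Tate pairing, which in terms of Hilbert symbols is
$$[\xi,\xi']_v=(\xi_1,\xi_2')_v\,(\xi_2,\xi_1')_v .$$
Every $\xi\in L_v$ satisfies
\begin{equation}\label{eq:relations}
(\xi_2,N)_v=(\xi_1,-b)_v,\qquad(\xi_1,N)_v=(\xi_2,b)_v,\qquad(\xi_1,\xi_2)_v=(\xi_1,-b)_v(\xi_2,b)_v .
\end{equation}
The first two relations express orthogonality to \eqref{eq:torsion}. For the third, $\xi_1u_1^2-\xi_2u_2^2=bN^2$ is soluble, so $(b\xi_1,-b\xi_2)_v=1$.

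\begin{lemma}\label{le:local}
Let $v\nmid2b$ be a prime, and let $\alpha,\beta\in\BZ_v$ not both be divisible by $v$. Let $c$ range over $\BQ_v^*/\BQ_v^{*2}$.
\begin{enumerate}
\item If $v\mid\alpha$ and $-b\sim1$ in $\BQ_v$, then $L_v=\{(c,1)\}$.
\item If $v\mid\beta$ and $b\sim1$ in $\BQ_v$, then $L_v=\{(1,c)\}$.
\item If $v^2\mid N$ and $M\sim1$ in $\BQ_v$, then $L_v=\{(c,c)\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be any uniformizer. Take $x=c$ in (1) and (2), and $x=M(\beta^2+c)$ in (3). This is the abscissa of a $\BQ_v$-point with the stated image. These images generate a group of order $4$.
\end{proof}

\subsection{Admissible local data}
A \emph{datum} consists of a finite set $S$ of places, containing $\infty$ and the primes dividing $2ad$, and a pair $(\alpha_v,\beta_v)$ for each $v\in S$. We require $(\alpha_\infty,\beta_\infty)=(a,1)$. At finite places we require $\alpha_v,\beta_v\in\BZ_v$ and $\alpha_v\beta_vN_v\ne0$, where $N_v=\alpha_v^2+\beta_v^2$. Let $L_v$ be the corresponding Kummer images. The datum is \emph{admissible} if
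\begin{itemize}
\item[(A1)] $\kappa_v:=(a\alpha_v,\beta_v)$ lies in $L_v$ for all $v\in S$;
\item[(A2)] $\prod_{v\in S}(a\alpha_v,-b)_v=\prod_{v\in S}(\beta_v,b)_v=1$;
\item[(A3)] $(N_v,b)_v=-1$ for at least one $v\in S$.
\end{itemize}

\begin{lemma}\label{le:exist}
If $(d,a)$ is not exceptional, an admissible datum exists.
\end{lemma}
\begin{proof}
At every place of $S$ not specified below take $(\alpha_v,\beta_v)=(a,1)$, so that $\kappa_v$ is trivial.

Suppose that $d\neq1$. Then $b$ is not in the subgroup of $\BQ^*/\BQ^{*2}$ generated by $-1$ and $2a$. Include in $S$ a prime $v\nmid2ad$ modulo which $-1$ and $2a$ are squares and $b$ is not. Take $\beta_v=1$ and $\alpha_v$ with $\ord_v(\alpha_v^2+1)=1$. Then $(N_v,b)_v=-1$. Since $2\alpha_v\equiv(1+\alpha_v)^2\bmod v$, the class $\kappa_v$ is trivial. So the datum is admissible.

Suppose that $d=1$, so $b\sim2a$. We claim that for two distinct primes $v\mid 2b$ there is $z\in\BZ_v$ with
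$$2z\sim1+z^2\quad\text{and}\quad(1+z^2,b)_v=-1.$$
Let $v\mid b$ be odd, and let $n$ be a non-residue modulo $v$. The smooth genus one curve $nw^2=1+4n^2u^4$ has an $\mathbf F_v$-point. This point has $u\neq0,\infty$ because $n$ is a non-residue. Put $z=2nu^2$, so that $2z$ is a non-residue. If $w=0$, then $2z=(1+z)^2$, which is absurd. So $1+z^2=nw^2$ is a non-residue too, and any lift of $z$ will do. For $v=2$, take $z=10$ if $b$ is even, so that $2z\sim1+z^2\sim5$. Take $z=1$ if $b\equiv\pm3\bmod8$. As $b$ is either composite or a prime $\equiv\pm3\bmod 8$, the claim follows.

At these two primes take $(\alpha_v,\beta_v)=(2,2z)$. Then $\kappa_v=(b,N_v)$, which lies in $L_v$ by \eqref{eq:torsion}. Each of the two primes contributes $+1$ to the first product in (A2) and $-1$ to the second, and (A3) holds.
\end{proof}

Given a datum, let $R$ be the finite group of pairs of square classes of $S$-units which lie in $L_v$ for all $v\in S$.

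\begin{lemma}\label{le:kill}
If an admissible datum exists, then there is one for which $R$ is trivial.
\end{lemma}
\begin{proof}
Take an admissible datum with $\#R$ minimal, and let $\omega=(\omega_1,\omega_2)\in R$.

Suppose that $\omega_2\notin\{1,-b\}$. Choose a prime $s\notin S$ modulo which $-b$ is a square and $\omega_2$ is not. Add it to $S$ with $(\alpha_s,\beta_s)=(s,1)$. By Lemma \ref{le:local}(1) the new datum is admissible. Let $R'$ be its group and let $\xi\in R'$. Then $[\xi,\omega]_v=1$ for all $v\ne s$, so Hilbert reciprocity gives
$$1=[\xi,\omega]_s=(-1)^{\ord_s\xi_1}.$$
As $\xi_2$ is a square at $s$, we get $\xi\in R$. Since $\omega\notin L_s$, this shows $R'\subsetneq R$, contradicting minimality.

If $\omega_1\notin\{1,b\}$, we argue in the same way with a prime $s$ modulo which $b$ is a square and $\omega_1$ is not, using $(\alpha_s,\beta_s)=(a,s)$ and Lemma \ref{le:local}(2).

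So $\omega\in\{1,b\}\times\{1,-b\}$. Then \eqref{eq:relations} gives $(\omega_1,N_v)_v=(\omega_2,N_v)_v=1$ for all $v\in S$. Now $(-1,N_v)_v=1$, because $N_v$ is a sum of two squares. Hence (A3) forces $\omega=(1,1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:generic}}
Take an admissible datum with $R$ trivial, and apply Proposition \ref{prop:primes} to its finite places. We obtain $\alpha,\beta>0$ and primes $\ell,p,q,r$. We may assume that for each $v\in S$ the group $L_v$ and the square classes of $\alpha,\beta,N$ are those of the datum. The curve $E=E_{\alpha,\beta}$ has good reduction outside $S\cup\{\ell,p,q,r\}$. The prime $\ell$ is a square at every place of $S$, and every $S$-unit is a square at $\ell$. Since $(\beta/\alpha)^2\equiv-1\bmod\ell$ and $\ell\equiv1\bmod 8$, both $\alpha$ and $\beta$ are non-residues modulo $\ell$.

By (A1), (A2) and \eqref{eq:relations}, each of the symbols
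$$(a\alpha,-b)_v,\quad(\beta,b)_v,\quad(a\alpha,N)_v,\quad(\beta,N)_v,\quad(a\alpha,\beta)_v$$
has product $1$ over $v\in S$. Note that $N$ is a square at $\ell$, $p$ and $q$. Hilbert reciprocity for these five symbols gives
$$\Big(\frac{-b}p\Big)=\Big(\frac bq\Big)=\Big(\frac{a\alpha}r\Big)=\Big(\frac\beta r\Big)=1,\qquad\Big(\frac\beta p\Big)=\Big(\frac{a\alpha}q\Big).$$
Reciprocity for $(\ell,\alpha)_v$, $(\ell,\beta)_v$ and $(\ell,N)_v$ gives
$$\Big(\frac\ell p\Big)=\Big(\frac\ell q\Big)=-1,\qquad\Big(\frac\ell r\Big)=1 .$$
In particular the three parts of Lemma \ref{le:local} describe $L_p$, $L_q$ and $L_\ell$.

Put $\kappa=(a\alpha,\beta)$ and $\eta=(\ell,\ell)$. Both are trivial at $r$, and both lie in $L_v$ for all $v\ne p,q$. The class $\kappa$ lies in both of $L_p,L_q$ or in neither, according to the sign of $\big(\frac\beta p\big)$. We have no control over this sign. But if it is $-1$, then $\kappa\eta$ lies in both. So one of $\kappa,\kappa\eta$, say $\kappa'$, belongs to $\Sel(E)$. On the other hand $\eta\notin\Sel(E)$.

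We claim that $\kappa'$ and the classes \eqref{eq:torsion} form a basis of $\Sel(E)$. Their valuations at $p$ and $r$ show that they are independent. Let $\xi\in\Sel(E)$. By reciprocity,
$$1=[\xi,\eta]_p[\xi,\eta]_q=(-1)^{\ord_p\xi_1+\ord_q\xi_2}.$$
After multiplying by $\kappa'$ if necessary, both coordinates of $\xi$ have even valuation at $p$ and $q$. Using \eqref{eq:torsion} we arrange the same at $r$. By the shape of $L_\ell$, one of $\xi,\xi\eta$ is then a pair of $S$-units modulo squares. It lies in $R$, so it is trivial. As $\eta\notin\Sel(E)$, we conclude that $\xi$ is trivial. This proves the claim.

By Lemma \ref{le:rankone}, $E(\BQ)$ has rank one and surjects onto $\Sel(E)$. So some point of infinite order has Kummer image $\kappa'\cdot(b,N)$. Its abscissa satisfies $x\sim aM\alpha\beta$. Lemma \ref{le:class} and \eqref{eq:map} finish the proof. \qed

\section{The exceptional surfaces}\label{se:exceptional}

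\subsection{Three direct cases}\label{se:direct}
If $b=1$, then $d\sim2a$. By \eqref{eq:isogeny} with $z=aT^2$, the surface has a section with $X=(1+a^2T^4)/(2aT^2)$. This section contains non-trivial points.

If $d=1$ and $b=2$, then $a=1$. Rational points of $\FS^{1,1}$ are Zariski dense by \cite[Theorem 1.4]{Huang}.

If $d=1$ and $b=\ell$ is a prime $\equiv7\bmod8$, then $a=2\ell$ is a congruent number \cite[Corollary 5.15]{Monsky}. The curve $w^2=a^2t^4-1$ has rational points at infinity, and its Jacobian $y^2=x^3+4a^2x$ is isogenous to $\BE^a$. So it has infinitely many rational points. All but finitely many give non-trivial points $(X,Y,T)=(a^2t^4,\,at^2w,\,t)$.

It remains to treat $d=1$, $a=2\ell$, with $\ell\equiv1\bmod8$ prime. We verify \eqref{eq:SPR} directly by a second descent, in the spirit of \cite{Harpaz}.

\begin{proposition}\label{prop:second}
For every prime $\ell\equiv1\bmod8$ there are primes $p,q$ such that both $\BE^{pq}$ and the curve $w^2=pq(t^4+4\ell^2)$ have infinitely many rational points.
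\end{proposition}

The second curve is isomorphic to $\CH_{2\ell}^{pq}$ via $t\mapsto1/t$. So this gives non-trivial points on $\FS^{1,2\ell}$.

\subsection{The Cassels--Tate pairing on congruent number curves}
Write $\BE^n$ as $y^2=x^3-n^2x$, with points of order two $e_0=(0,0)$ and $e_\pm=(\pm n,0)$. We identify the groups $\BE^n[2]$ with one group $\BE[2]$, so that $\operatorname{H}^1(\BQ,\BE[2])=\BQ^*/\BQ^{*2}\otimes\BE[2]$. The torsor attached to $c\otimes e$ is
\begin{equation}\label{eq:torsor}
w^2=c\big((ct^2-A)^2-4B\big),\qquad(A,B)=\begin{cases}(0,-n^2)&\text{if }e=e_0,\\(\pm3n,2n^2)&\text{if }e=e_\pm,\end{cases}
\end{equation}
and $e$ acts on it by $(t,w)\mapsto(-t,-w)$ (cf. \cite[X.4.9]{Silverman}). For $e=e_0$ it is isomorphic to $w^2=c(t^4+4(n/c)^2)$.

\begin{lemma}\label{le:selmer}
Let $n=ps_1\cdots s_k$ be a product of distinct primes which are quadratic residues modulo each other, with $p\equiv5$ and $s_j\equiv1\bmod8$. Then
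$$\Sel(\BE^n)=\delta(\BE^n[2])\oplus\langle p\otimes e_0\rangle\oplus\bigoplus_js_j\otimes\BE[2].$$
\end{lemma}
\begin{proof}
The case $k=0$ is classical, see the proof of \cite[Proposition 4.6]{Huang}. In the coordinates $(x,x-n,x+n)$ we have $\delta(e_0)=(-1,-n,n)$ and $\delta(e_+)=(n,2,2n)$. So the local Kummer image at $s_j$ is $s_j\otimes\BE[2]$. Since $s_j$ is a square at all other places dividing $2n\infty$, the group $s_j\otimes\BE[2]$ lies in $\Sel(\BE^n)$. Modulo these groups, a Selmer class has coordinates in $\langle-1,2,p\rangle$. Such classes are trivial at each $s_j$, and the local conditions at $2,p,\infty$ are the same for $\BE^n$ and $\BE^p$. The lemma follows.
\end{proof}

We use the homogeneous space definition of the pairing \cite[\S12.1]{PS} in the following case. Let $\xi$ and $c\otimes e$ be Selmer classes, with $c$ not a square, and let $\mathcal T$ be the torsor of $\xi$. Let $D$ be a divisor on $\mathcal T$ defined over $\BQ(\sqrt c)$, of class $e\in\operatorname{Pic}^0$, and let $\bar D$ be its conjugate. If $h\in\BQ(\mathcal T)$ has divisor $D+\bar D$, then
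\begin{equation}\label{eq:CT}
\langle\xi,c\otimes e\rangle=\prod_v(h(P_v),c)_v
\end{equation}
for any points $P_v\in\mathcal T(\BQ_v)$ away from the zeros and poles of $h$.

\begin{lemma}\label{le:CT}
Let $n$ be as in Lemma \ref{le:selmer}, and let $s$ be one of the $s_j$. Suppose that the torsor of $\xi\in\Sel(\BE^n)$ is $w^2=g(t)\bar g(t)$, where $g,\bar g$ are conjugate quadratic polynomials over the ring of integers of a quadratic field $k'$. Suppose that only primes dividing $2n$ divide the discriminant of $g\bar g$. Let $e$ be the class of the difference of the two points where $g=0$, and put $h=g+\bar g+2w$. Then
$$\langle\xi,s\otimes e\rangle=(h(P),s)_s$$
for any affine $\BQ_s$-point $P=(t,w)$ with $h(P)\neq0$. If $s$ splits in $k'$ and $w\ne0$, this equals $(g(t),s)_s$.
\end{lemma}
\begin{proof}
We have $gh=(g+w)^2$. Hence $\dv h=2D$ with $D$ rational of class $e$, and \eqref{eq:CT} applies. Let $v\ne s$ be a place at which $s$ is not a square. Then $v\nmid2n\infty$. So $g$ and $\bar g$ are coprime binary forms modulo the primes above $v$, and in particular $v$ is unramified in $k'$. Thus $g(P_v)$, and with it $h(P_v)$, has even valuation, and the factor at $v$ is $1$. The last assertion also follows from $gh=(g+w)^2$.
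\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}

\subsubsection{Choice of $q$}
Let $\mu_1\in\BZ[i]$ and $\mu_2\in\BZ[\sqrt2]$ have norm $\ell$. Each of $\mu_1,\mu_2,\mu_1\mu_2$ has odd valuation at exactly two of the four primes of $\BQ(\zeta_8)$ above $\ell$. So none of them is a square in $F_1=\BQ(\zeta_8,\sqrt\ell)$. At the primes of $F_1$ above $\ell$, the $\mu_j$ have even valuation and $\sqrt\ell$ has odd valuation. Hence $\mu_1,\mu_2,\sqrt\ell$ are independent in $F_1^*/F_1^{*2}$. By Chebotarev's theorem there are a prime $q$, split completely in $F_1$, and an embedding $F_1\subset\BQ_q$, such that
\begin{equation}\label{eq:q}
\mu_1,\ \mu_2,\ \sqrt\ell\quad\text{are non-residues modulo }q.
\end{equation}
Let $\iota\in\BZ_q$ be the image of $i$.

\subsubsection{Choice of $p$}
Let $\theta=(1+i)\sqrt\ell$, a root of $t^4+4\ell^2$, and let $F=\BQ(\theta)=\BQ(i,\sqrt\ell)$. This polynomial has four simple roots in $\mathbf F_q$. So there is $t_0\in\BZ$ with $\ell(t_0^4+4\ell^2)\equiv2\iota q\bmod q^2$. By Dirichlet's theorem for ray classes of $F$, there is $\gamma\in\mathcal O_F$ which is close to
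$$t_0-\theta\ \text{ in }F\otimes\BQ_q,\qquad1\ \text{ in }F\otimes\BQ_\ell,\qquad(1+2i,1)\ \text{ in }F\otimes\BQ_2=\BQ_2(i)^2,$$
and whose divisor away from $q$ is a single prime of degree one. Thus $N_{F/\BQ}(\gamma)=pq$, where the prime $p$ splits completely in $F$ and
\begin{equation}\label{eq:p}
p\equiv5\bmod8,\qquad\ell p\equiv2\iota=(1+\iota)^2\bmod q.
\end{equation}
So $\ell,p,q$ are quadratic residues modulo each other. Lemma \ref{le:selmer} applies to $\BE^{pq}$ and to $\BE^{n}$, where $n=\ell pq$.

\subsubsection{Three computations}
(a) \emph{On $\BE^n$ we have $\langle\ell\otimes e,q\otimes e\rangle=-1$ for all $e\ne0$.} The torsor \eqref{eq:torsor} of $\ell\otimes e$ is $w^2=g\bar g$ with $g=\mu(\ell t^2-A+2\sqrt B)$. Here $\mu=\mu_1$ for $e=e_0$, and $\mu=\mu_2$ otherwise. Translation by $e$ exchanges the roots of $g$. As $q\mid n$, the value $t=1$ lifts to a $\BQ_q$-point, and $g(1)\equiv\mu\ell\bmod q$. We conclude by Lemma \ref{le:CT} and \eqref{eq:q}.

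(b) \emph{The pairing on $q\otimes\BE[2]$ is trivial for $\BE^n$ and non-trivial for $\BE^{pq}$.} Let $m\in\{\ell p,p\}$. The torsor of $q\otimes e_0$ under $\BE^{mq}$ is $w^2=q(t^4+4m^2)$. Let $0_\pm$ and $\infty_\pm$ be the points above $t=0$ and $t=\infty$. They are defined over $\BQ(\sqrt q)$, and $D=0_+-\infty_+$ satisfies $D+\bar D=\dv t$. Both $0_+-0_-$ and $\infty_+-\infty_-$ have class $e_0$, so $2D$ is principal. Since $0_+\neq\infty_\pm$, the class of $D$ is $e_+$ or $e_-$. By \eqref{eq:CT} we must compute $\prod_v(t(P_v),q)_v$.

If $v\neq q$ and $q$ is not a square at $v$, then $v\nmid2m\infty$, and the equation forces $t(P_v)$ to be a unit. At $q$ the equation forces $t^2\equiv\pm2\iota m\bmod q$. So the product is the quartic residue symbol $\big(\frac{2\iota m}q\big)_4$. For $m=\ell p$ it is $1$ by \eqref{eq:p}. For $m=p$ it is then $-1$ by \eqref{eq:q}.

(c) \emph{On $\BE^n$ the class $\xi=pq\otimes e_0$ is orthogonal to $\ell\otimes\BE[2]$ and $q\otimes\BE[2]$.} Its torsor is
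$$w^2=pq(t^4+4\ell^2)=N_{F/\BQ}\big(\gamma(t-\theta)\big).$$
For each quadratic subfield $k'\subset F$ apply Lemma \ref{le:CT} with $g=N_{F/k'}(\gamma(t-\theta))$. The three subfields give the three partitions of the roots into pairs, hence all three non-zero $e$. At $q$ take $t=t_0$. Then $\gamma(t_0-\theta)$ is a square in $F\otimes\BQ_q$, so $g(t_0)$ is a square and the symbol is $1$. At $\ell$ take $t=1$. Then $g(1)\equiv\bar g(1)\equiv1$ modulo the primes above $\ell$. We may take $w\equiv1$, so that $h\equiv4\bmod\ell$, and again the symbol is $1$.

\subsubsection{Conclusion}
By (a), the pairing between $\ell\otimes\BE[2]$ and $q\otimes\BE[2]$ on $\BE^n$ is perfect. By (b), the second space is isotropic. So the pairing is non-degenerate on their direct sum. With (c) and Lemma \ref{le:selmer}, this gives
$$\Sel^\circ(\BE^n)=\delta(\BE^n[2])\oplus\langle\xi\rangle .$$
By Lemma \ref{le:rankone}, the torsor $w^2=pq(t^4+4\ell^2)$ is trivial and has infinitely many rational points. Finally $\Sel(\BE^{pq})$ has dimension $5$, and its pairing is non-trivial by (b). So $\dim\Sel^\circ(\BE^{pq})=3$, and $\BE^{pq}$ has rank one. \qed

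\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:HP}}
By Proposition \ref{prop:generic}, \S\ref{se:direct} and Proposition \ref{prop:second}, every surface $\FS^{d,a}$ has a non-trivial rational point. Proposition \ref{prop:onepoint} gives both theorems. \qed

\section{Remarks and questions}\label{se:remarks}

We have not proved (HP) over $\BQ$ when $2a$ is not a square. Theorem \ref{thm:main}(3) establishes, for all $a$ and $d$, the necessary condition for (HP) found in \cite[Theorem 1.5]{Huang}. However, $X^2-1$ is a square at every point produced by \eqref{eq:map}. So these points lie in a thin subset of the surface, even though their $T$-coordinates form a non-thin subset of $\BQ$. It would be interesting to find, for every $d$, a curve of genus at most one on $\FS^{d,1}$ which has infinitely many rational points and lifts to none of the double covers defined by the three $2$-isogenies onto $\BE^1$.

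\end{document}
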